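\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\bs}[1]{{\boldsymbol #1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Divergence of the conductivity in Model E]
{Critical divergence of the conductivity in three dimensional Model E}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It was predicted in \cite{FMSSS, HHS} that the thermal conductivity
diverges at the superfluid transition. We prove this for Model E with
fixed length spins on the cubic lattice, that is, for plane rotators
whose angular momentum is conserved. The Green-Kubo conductivity is at
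least of order $|\log (\beta_c-\beta)|$. At the critical point and at
Laplace frequency $\lambda$, it exceeds $\lambda^{-1/6+o(1)}$ along a
sequence $\lambda\to0$. The predicted rate is $\lambda^{-1/3}$. As
part of the proof we show that the anomalous dimension of the three
dimensional XY model, if it exists, is at most $1/2$.
\end{abstract}

\subjclass[2020]{primary 82C27; secondary 60K35, 82B20}

\keywords{Critical dynamics, Green-Kubo formula, XY model,
superdiffusivity}

\maketitle

\section{Introduction}
\label{sec0}

Transport coefficients are usually finite in three dimensions. At a
critical point this may fail, because the current of a conserved
quantity can couple to the slow fluctuations of the order parameter.
The best known example is the thermal conductivity of liquid helium at
the superfluid transition. Its standard description is Model E of
Halperin, Hohenberg and Siggia \cite{HHS, HH}. A complex order
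parameter precesses at a rate given by a conserved density, and the
current of this density is the gradient of the phase. The density
represents heat in helium, and the magnetization along the hard axis
in a planar magnet.

Ferrell, Menyh\'ard, Schmidt, Schwabl and Sz\'epfalusy \cite{FMSSS}
predicted in 1967 that the conductivity grows like the square root of
the correlation length. This corresponds to the dynamic exponent
$z=3/2$, and to a conductivity of order $\lambda^{1-2/z} =
\lambda^{-1/3}$ at the critical point and at frequency $\lambda$. The
divergence was measured by Ahlers \cite{A} and derived by the
renormalization group in \cite{HHS, DDP}. Simulations can be found in
\cite{KL} and in the recent work \cite{CMOSS}. To our knowledge, it
had not been proved that the conductivity of the three dimensional
model is unbounded.

Divergent Green-Kubo integrals have been established for lattice gases
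in one and two dimensions \cite{LQSY, LRY}, by a variational bound on
the resolvent. The invariant measures of those systems are product
measures, and the bound can be computed in Fourier space. Here the
invariant measure is the near critical XY model on $\bb Z^3$. Its
critical two point function is expected to decay as $|x|^{-1-\eta}$
with $\eta\approx 0.04$, and the classical bounds \cite{FSS, S} give
only $0\le\eta\le1$. Duminil-Copin and Panis \cite{DP} obtained
$\eta\le 1/2$ for the Ising and $\varphi^4$ models. Their proof uses
the switching principle for random currents of one component spins.

In this paper we prove that the conductivity diverges at the critical
point, for all values of the kinetic coefficients. The rate is at
least logarithmic, uniformly down to zero frequency (Theorem
\ref{t1}). At the critical point we obtain a power along a sequence of
frequencies, so that $z\le 12/7$ if $z$ exists (Theorem \ref{t2}). We
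do not reach the predicted exponent; the obstruction is discussed at
the end of the paper.

The test functions in the variational bound are block versions of the
current. A Ward identity gives their overlap with the current,
reflection positivity bounds their variance, and a Gaussian inequality
bounds their rate of decay. These estimates are effective at the
scales where the two point function decays more slowly than
$|x|^{-2}$. To produce such scales we extend the bound $\eta\le1/2$ to
plane rotators.

\section{The model}
\label{sec1}

Let $e_1,e_2,e_3$ be the unit vectors of $\bb Z^3$, $|x|$ the maximum
norm, $\Lambda_n=\{x:|x|\le n\}$ and $\tau_x$ the translation by $x$.
We write $x\sim y$ for nearest neighbors and $\sum_{\{x,y\}}$ for a
sum over edges. Each site of the torus $(\bb Z/N\bb Z)^3$ carries an
angle $\theta_x$ and a momentum $p_x\in\bb R$. Put
$$
\psi_x \;=\; e^{i\theta_x}\;, \qquad \theta_{x,y}\;=\;\theta_x-\theta_y\;,
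\qquad H \;=\; -\beta\sum_{\{x,y\}}\cos\theta_{x,y}\;.
$$
Fix $\gamma\ge0$ and $\nu>0$. The generator of the dynamics is $\mc L
= \mc A+\gamma\mc S_\theta+\nu\mc S_p$, where
\begin{gather*}
\mc A \;=\; \sum_x \big\{ p_x\partial_{\theta_x}
- (\partial_{\theta_x}H)\,\partial_{p_x}\big\}\;, \qquad
\mc S_\theta \;=\; \sum_x \big\{ \partial^2_{\theta_x}
- (\partial_{\theta_x}H)\,\partial_{\theta_x}\big\}\;, \\
\mc S_p \;=\; \sum_{\{x,y\}} \big\{ (\partial_{p_x}-\partial_{p_y})^2
- (p_x-p_y)(\partial_{p_x}-\partial_{p_y})\big\}\;.
\end{gather*}
This is Model E with order parameter $\psi$ and conserved density $p$.
A coupling constant in front of $\mc A$ can be removed by a change of
time. One may also take for $\mc S_p$ the generator which exchanges
the momenta across each edge at rate one. The results and the proofs
are the same. With this choice and $\gamma=0$ the dynamics conserves
the energy as well.

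\subsection{The invariant states}
Let $\la\cdot\ra_N$ be the probability measure with density
proportional to $\exp\{-H-\sum_x p_x^2/2\}$. In its $L^2$ space $\mc
A$ is antisymmetric, while $\mc S_\theta$ and $\mc S_p$ are symmetric
and nonpositive. The angles are distributed according to the XY model.
We need four classical facts about it.

\smallskip
\noindent{\it Ginibre's inequalities} \cite{G}. On a finite graph with
nonnegative couplings, and for all integer vectors $m$, $m'$,
\begin{equation}
\label{gin}
\la \cos m\cdot\theta\ra\;\ge\;0\;, \qquad
\la \cos m\cdot\theta\,;\,\cos m'\cdot\theta\ra\;\ge\;0\;,
\end{equation}
where the semicolon denotes covariance. Thus $\la \cos m\cdot\theta\ra$
increases with the couplings. The states $\la\cdot\ra_S$ with free
boundary conditions on finite sets $S$ therefore converge as
$S\uparrow\bb Z^3$. The limit $\la\cdot\ra$ has the symmetries of the
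lattice and is left continuous in $\beta$. Let
$$
G(x)=\la\psi_0\bar\psi_x\ra\;, \quad g(t)=G(\lceil t\rceil e_1)\;, \quad
\chi_n=\sum_{x\in\Lambda_n}G(x)\;, \quad
G_S(x,y)=\la\psi_x\bar\psi_y\ra_S\;,
$$
with $G_S(x,y)=0$ unless $x,y\in S$. The critical point is
$\beta_c=\sup\{\beta: \sum_xG(x)<\infty\}$. It is positive and finite
\cite{S, FSS}.

\smallskip
\noindent{\it The Messager--Miracle-Sol\'e inequalities} \cite{MMS}.
The function $g$ is nonincreasing and
\begin{equation}
\label{mms}
g(3|x|)\;\le\;G(x)\;\le\;g(|x|)\;.
\end{equation}

\noindent{\it The Lieb--Rivasseau inequality} \cite{L, R}. On any
graph, let $S$ be a finite set containing $0$, and let $\partial S$ be
the set of its sites which have a neighbor outside $S$. Then
$\la\psi_0\bar\psi_z\ra\le\sum_{x\in\partial S}G_S(0,x)
\la\psi_x\bar\psi_z\ra$ for $z\notin S$. If $\varphi_\beta(S) =
\sum_{x\in\partial S}G_S(0,x)$ is less than one, iteration gives
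exponential decay. This condition is open in $\beta$, so that
\begin{equation}
\label{lr}
\varphi_{\beta_c}(S)\;\ge\;1 \quad\text{for every finite
$S\subset\bb Z^3$ containing $0$}\;.
\end{equation}
For $\beta<\beta_c$ we have $\varphi_\beta(\Lambda_n)\to0$. Hence the
two point function decays exponentially, on $\bb Z^3$ and uniformly on
large tori, and there is no spontaneous magnetization. The translation
invariant Gibbs state is then unique \cite{BFL}. In particular,
$\la\cdot\ra_N$ converges to $\la\cdot\ra$ on local functions of the
angles.

\smallskip
\noindent{\it Reflection positivity} \cite{FILS}. Let $\Theta$ be the
reflection in a plane $\{x_i=t/2\}$ or $\{x_i\pm x_j=t\}$, $t\in\bb
Z$. Then $\la\overline{\Theta F}\,F\ra\ge0$ for every bounded local
function $F$ supported in a closed half space bounded by this plane.

\smallskip
From now on $\beta_c/2\le\beta\le\beta_c$. The letters $c$, $C$ denote
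positive constants which depend only on $\gamma$, $\nu$ and on the
exponent $s$ introduced below. By \eqref{gin}, $g(1)\ge c$.

\subsection{Green-Kubo formula}
With $\Delta$ the lattice Laplacian, the conservation law reads
$$
\mc Lp_x \;=\; \nu\Delta p_x+\sum_{i=1}^3\{j^i_{x-e_i}-j^i_x\}\;, \qquad
j^i_x\;=\;\beta\sin\theta_{x,x+e_i}\;.
$$
Let $J=\sum_xj^1_x$. For $\beta<\beta_c$ and $\lambda>0$, the
conductivity is given by
$$
\kappa_\beta(\lambda)\;=\;\nu\;+\;\liminf_{N\to\infty}\frac1{N^3}
\int_0^\infty dt\, e^{-\lambda t}\,\la J\, e^{t\mc L}J\ra_N \;\ge\;\nu\;.
$$
We define its critical value from the disordered side:
$\kappa_c(\lambda)=\liminf_{\beta\uparrow\beta_c}\kappa_\beta(\lambda)$.

\begin{theorem}
\label{t1}
There is $c>0$ such that for all $\beta_c/2\le\beta<\beta_c$ and
$0<\lambda\le1$,
$$
\kappa_\beta(\lambda)\;\ge\;c\,\log\frac1{\lambda+\beta_c-\beta}\;\cdot
$$
In particular, $\liminf_{\lambda\to0}\kappa_\beta(\lambda)$ tends to
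infinity as $\beta\uparrow\beta_c$.
\end{theorem}

\begin{theorem}
\label{t2}
We have
$$
\limsup_{\lambda\to0}\frac{\log\kappa_c(\lambda)}{\log\lambda^{-1}}
\;\ge\;\frac16\;\cdot
$$
If $g(n)=n^{-1-\eta+o(1)}$ at $\beta_c$, then $\eta\le1/2$ and
$\kappa_c(\lambda)\ge\lambda^{-(1-\eta)/(4-2\eta)+o(1)}$ as
$\lambda\to0$.
\end{theorem}

For $\eta\approx0.04$ the last exponent is about $0.245$. Both
theorems follow from a static and a dynamic estimate. Let
$$
\pi_n\;=\;\sum_{k=1}^nk\,g(k)\;, \qquad
\pi'_n\;=\;\sum_{k=1}^n\sqrt k\,g(k)\;.
$$

\begin{proposition}
\label{p1}
There is $c>0$ such that $\pi_n\,\pi'_n\ge c\sqrt n$ whenever
$n^6(\beta_c-\beta)\le c$.
\end{proposition}

Fix $0<s<1$, and put $b(n)=n^{2-s}g(n)$ and $b^*(n)=\max_{1\le k\le
n}b(k)$. An integer $n\ge6$ is called \emph{regular} if $b^*(n)\le
2b(n)$.

\begin{proposition}
\label{p2}
Let $\beta<\beta_c$ and $0<\lambda\le1$.
\begin{itemize}
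\item[(a)] If $n$ is regular, then $\kappa_\beta(\lambda)\ge
c\,\{\lambda n+(\lambda n^2)^{-s/2}\}^{-1}$.
\item[(b)] If $n_1,\dots,n_k$ are regular, $n_{i+1}\ge2n_i$ and
$n_k\le\lambda^{-1}$, then $\kappa_\beta(\lambda)\ge ck$.
\end{itemize}
\end{proposition}

\noindent{\bf Proof of Theorem \ref{t1}.}
For $s<1/2$ we have $\pi_n\le Cn^sb^*(n)$ and $\pi'_n\le Cb^*(n)$.
Proposition \ref{p1} gives
\begin{equation}
\label{bstar}
b^*(n)\;\ge\;c\,n^{(1-2s)/4} \quad\text{if}\quad
n^6(\beta_c-\beta)\le c\;.
\end{equation}
Take $s=1/4$ and $n=\lfloor c(\lambda+\beta_c-\beta)^{-1/6}\rfloor\le
\lambda^{-1}$. Since $\kappa_\beta\ge\nu$, we may assume that $n$ is
large. As $g$ is nonincreasing, $b^*(2k)\le4b^*(k)$, and $b^*(1)\le1$.
By \eqref{bstar}, $b^*$ increases on at least $c\log n$ of the
intervals $(2^i,2^{i+1}]$ contained in $(8,n]$. Each of these contains
a regular integer. Keep every second one and apply Proposition
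\ref{p2}(b). \qed

\smallskip
\noindent{\bf Proof of Theorem \ref{t2}.}
If $n\ge6$ and $b(n)=b^*(n)$ at $\beta_c$, then $n$ is regular for all
$\beta$ close to $\beta_c$, by left continuity. The bound of
Proposition \ref{p2}(a) thus holds for $\kappa_c$ and such $n$. It
gives
$$
\kappa_c(\lambda)\;\ge\;c\,\lambda^{-s/(2+2s)} \quad\text{for}\quad
\lambda=n^{-(2+2s)/(2+s)}\;.
$$
For $s<1/2$ there are infinitely many such $n$, by \eqref{bstar}.
Letting $s\uparrow1/2$ proves the first claim.

Assume that $\eta$ exists. Since $b$ is unbounded for every $s<1/2$,
$\eta\le1/2$. Lemma \ref{slide} below gives $\eta\ge0$. Take
$0<s<1-\eta$, and let $n$ maximize $b$ on
$[1,\lambda^{-(2+s)/(2+2s)}]$. Since $b(k)=k^{1-\eta-s+o(1)}$, we have
$n=\lambda^{-(2+s)/(2+2s)+o(1)}$. Hence
$\kappa_c(\lambda)\ge\lambda^{-s/(2+2s)+o(1)}$, and we let
$s\uparrow1-\eta$. \qed

\smallskip
Sections \ref{sec2} and \ref{sec3} contain the tools. Proposition
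\ref{p1} is proved in Section \ref{sec4} and Proposition \ref{p2} in
Section \ref{sec5}.

\section{Path representation}
\label{sec2}

We use the expansion of Brydges, Fr\"ohlich and Spencer \cite{BFS}. As
we need it for couplings of both signs, we derive it here.

Let $\rho_0$ be the uniform probability measure on the unit circle.
For $k\ge1$, let $\rho_k$ have density $(1-|z|^2)^{k-1}/\{\pi(k-1)!\}$
on the unit disc. Then $\int z^a\bar z^b\,d\rho_k =
\delta_{a,b}\,a!/(a+k)!$. Consequently $\int zF\,d\rho_k =
\int\partial_{\bar z}F\,d\rho_{k+1}$ for every polynomial $F(z,\bar z)$.

Given a finite graph $V$ with real couplings $K_{uv}$, and $\mb
n\in\{0,1,\dots\}^V$, set
$$
I_{\mb n}[F]\;=\;\int F\,\exp\Big\{\sum_{\{u,v\}}K_{uv}\,
{\rm Re}\,(z_u\bar z_v)\Big\}\prod_{v\in V}\rho_{n_v}(dz_v)\;.
$$
Notice that $I_{\mb n}[1]$ is a power series in the couplings with
nonnegative coefficients. The one site identity gives
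$$
I_{\mb n}[z_uF]\;=\;I_{\mb n+\mb 1_u}[\partial_{\bar z_u}F]
\;+\;\sum_{v\sim u}(K_{uv}/2)\,I_{\mb n+\mb 1_u}[z_vF]\;.
$$
We iterate this formula. The remainder after $k$ steps is
$O(a^k/k!)$ for some $a$, because $\rho_n$ has mass $1/n!$. For a
nearest neighbor path $\omega$, possibly of length zero, let
$w(\omega)$ be the product of $K_{uv}/2$ over its steps. Let $\mb
n(\omega)$ count its visits to each site, endpoints included. We get
\begin{equation}
\label{ibp}
I_{\mb n}[z_uF]\;=\;\sum_{v}\sum_{\omega:u\to v}w(\omega)\,
I_{\mb n+\mb n(\omega)}[\partial_{\bar z_v}F]\;,
\end{equation}
and by induction, with $\sigma$ running over permutations,
\begin{equation}
\label{wick}
I_{\mb n}\Big[\prod_{i=1}^kz_{u_i}\bar z_{v_i}\Big]\;=\;
\sum_\sigma\sum_{\omega_i:u_i\to v_{\sigma(i)}}
I_{\mb n+\sum_i\mb n(\omega_i)}[1]\,\prod_{i=1}^kw(\omega_i)\;.
\end{equation}
Monomials with unequal numbers of factors $z$ and $\bar z$ have
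integral zero. All these series converge absolutely, as one sees on
replacing $K$ by $|K|$.

A first consequence is the Gaussian inequality of \cite{B, D}, in the
following form.

\begin{lemma}
\label{gauss}
Consider the XY model on a finite graph, or the state $\la\cdot\ra$,
and write $G_{xy}=\la\psi_x\bar\psi_y\ra$. Then
\begin{equation}
\label{perm}
0\;\le\;\Big\la\prod_{i=1}^k\psi_{u_i}\bar\psi_{v_i}\Big\ra\;\le\;
\sum_\sigma\prod_{i=1}^kG_{u_iv_{\sigma(i)}}\;,
\end{equation}
\begin{equation}
\label{four}
\max\big\{|\la\cos\theta_{x,y}\,;\cos\theta_{u,v}\ra|\,,\,
|\la\sin\theta_{x,y}\sin\theta_{u,v}\ra|\big\}\;\le\;
G_{xu}G_{yv}+G_{xv}G_{yu}\;.
\end{equation}
\end{lemma}

\begin{proof}
Take $K=\beta$. Given the moduli $r_v=|z_v|\le1$, the arguments of the
$z_v$ form an XY model with couplings $\beta r_ur_v$. By \eqref{gin},
$0\le I_{\mb n}[F]\le\la F\ra\, I_{\mb n}[1]$ for every monomial $F$.
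Hence \eqref{ibp} yields $\la\psi_uF\ra\le\sum_vG_{uv}
\la\partial_{\bar\psi_v}F\ra$, and \eqref{perm} follows by induction.

Let $a_\pm=\la\cos(\theta_{x,y}\pm\theta_{u,v})\ra-G_{xy}G_{uv}$. By
\eqref{perm}, $a_+\le G_{xv}G_{yu}$ and $a_-\le G_{xu}G_{yv}$. By
\eqref{gin}, $a_++a_-\ge0$. So $|a_+|$ and $|a_-|$ are bounded by the
right side of \eqref{four}. The two quantities on the left side are
$|a_+\pm a_-|/2$.
\end{proof}

\section{Variance of odd functions}
\label{sec3}

The correlations of the current are not known to be absolutely
summable at $\beta_c$. We shall bound their sum by using that the
current is odd under the reflection $\mc R(x_1,x_2,x_3) =
(-x_1,x_2,x_3)$.

Let $u$ be one of the vectors $e_i$, $e_i\pm e_j$ ($i\neq j$), and let
$\Theta$ be the reflection in the plane $\{x\cdot u=0\}$. The form
$(F,F')=\la\overline{\Theta F}F'\ra$ is nonnegative on bounded local
functions supported in $\{x\cdot u\ge0\}$, and $T=\tau_u$ is symmetric
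for it. It is also a contraction, by repeated use of the Schwarz
inequality and the boundedness of $(F,T^kF)$. If $u=e_i$, positivity
in the plane $\{x_i=-1/2\}$ shows that $T\ge0$. Now let $\Phi$ be
supported in $\{|x_1|\le\ell\}$, with $\mc R\Phi=\pm\Phi$. Taking
$F=\tau_{\ell e_1}\Phi$ we see that
\begin{equation}
\label{sign}
t\mapsto\pm\la\bar\Phi\,\tau_{te_1}\Phi\ra \ \text{ is even, and is
nonnegative and nonincreasing for $t\ge2\ell$}\;.
\end{equation}

For a bounded local function $f$ write $\Vert f\Vert^2=\la|f|^2\ra$,
$C_f(x)=\la\bar f\,\tau_xf\ra$ and
$$
M_f(R)\;=\;\sup_{|x|\ge R}\,\max_{\sigma,\sigma'}\,
|\la\overline{\sigma f}\;\tau_x\sigma'f\ra|\;\le\;\Vert f\Vert^2\;,
$$
where $\sigma$, $\sigma'$ run over the lattice symmetries which fix
the origin. The next lemma is a version for local functions of the
gradient estimate of \cite{AD}.

\begin{lemma}
\label{grad}
Let $f$, $h$ be supported in $\Lambda_\ell$. If $v\in(2\bb Z)^3$,
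$|v|\le2\ell$ and $|x|\ge40\ell$, then
$$
|\la\bar h\,(\tau_{x+v}f-\tau_xf)\ra|\;\le\;\frac{C\ell}{|x|}\,
\big\{M_f(|x|/20)\,M_h(|x|/20)\big\}^{1/2}\;.
$$
\end{lemma}

\begin{proof}
By symmetry we may assume $x_1=|x|$ and $x_2,x_3\ge0$. The vectors
$e_1$, $e_1+e_2$, $e_1+e_3$ form a basis of $\bb Z^3$. Expanding $v$
in this basis, it is enough to bound $\la\bar
h(\tau_{y+2mu}f-\tau_yf)\ra$, where $u$ is one of the three vectors,
$0\le m\le3\ell$ and $|y-x|\le10\ell$. Notice that $y\cdot u\ge|x|/2$.

Let $q=\lfloor|x|/20\rfloor$, $F=\tau_{qu}\Theta h$ and
$F'=\tau_{y-3qu}f$. Since $q\ge2\ell$ and $(y-3qu)\cdot u\ge|x|/5$,
both functions are supported in the half space $\{z: z\cdot u\ge0\}$.
For the same reason $(F,F)\le M_h(|x|/20)$ and $(F',F')\le
M_f(|x|/20)$. The quantity to be estimated equals
$(F,T^{2q}(T^{2m}-1)F')$. The operator in this expression has norm at
most $\sup_{0\le t\le1}t^q(1-t^m)\le m/q$.
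\end{proof}

\begin{lemma}
\label{odd}
Let $f$ be supported in $\Lambda_\ell$. If $\mc Rf=-f$ and $C_f$ is
absolutely summable, then for every $\mb k\in\bb R^3$,
$$
\widehat C_f(\mb k)\;:=\;\sum_xe^{i\mb k\cdot x}C_f(x)\;\le\;
C\ell^3\Vert f\Vert^2\;+\;C\ell^2\sum_{R\ge\ell}M_f(R)\;.
$$
\end{lemma}

\begin{proof}
Let $a(t)=\sum_{y:y_1=0}e^{i\mb k\cdot y}C_f(y+te_1)$. This is the
limit, as $n\to\infty$, of $(2n+1)^{-2}\la\bar\Phi\,\tau_{te_1}\Phi\ra$
for the odd function $\Phi=\sum_{y\in\Lambda_n,\,y_1=0}e^{i\mb k\cdot
y}\tau_yf$. Hence $a$ is real and positive definite, so that
$|a(t)|\le a(0)$ and $\sum_ta(t)\ge0$. By \eqref{sign}, $a(t)\le0$ for
$|t|\ge2\ell$. Therefore
$$
\widehat C_f(\mb k)\;\le\;\sum_t|a(t)|\;\le\;2\sum_{|t|<2\ell}|a(t)|
\;\le\;8\ell\, a(0)\;\le\;8\ell\,\{a(0)-a(2\ell)\}\;.
$$
The last difference is at most $\sum_{y:y_1=0}|C_f(y)-C_f(y+2\ell
e_1)|$. The terms with $|y|<40\ell$ contribute at most $C\ell^2\Vert
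f\Vert^2$. By Lemma \ref{grad}, the others contribute at most
$C\ell\sum_{R\ge\ell}M_f(R)$.
\end{proof}

Aizenman and Duminil-Copin \cite{AD} proved a sliding scale infrared
bound for one component spins. The last two lemmas give it for
rotators.

\begin{lemma}
\label{slide}
For $n\ge2$ and $R\ge12n$ we have $g(R)\le C\chi_n/(n^2R)$. In
particular, $g(R)\le C/R$ for all $R\ge1$.
\end{lemma}

\begin{proof}
By left continuity we may assume $\beta<\beta_c$. Let $\ell=\lfloor
n/2\rfloor$ and let $h$ be the average of $\psi_x$ over
$\Lambda_\ell$. Then $\Vert h\Vert^2\le C\chi_n/n^3$. Put
$f=\tau_{\ell e_1}h-\tau_{-\ell e_1}h$. Each $\sigma'f$ is a
difference of two translates of $h$, and Lemma \ref{grad} gives
$$
M_f(R)\;\le\;C\,(\ell/R)\,\Vert h\Vert\,M_f(R/40)^{1/2}
$$
for $R\ge100\ell$. The same bound is trivial for smaller $R$, because
$M_f\le4\Vert h\Vert^2$. Applying it twice, we get $M_f(R)\le C\Vert
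h\Vert^2(\ell/R)^{3/2}$. Since $\widehat C_f(\mb k)=4\sin^2(\ell
k_1)\widehat C_h(\mb k)$, Lemma \ref{odd} and symmetry yield
$$
\widehat C_h(\mb k)\,\sum_{i=1}^3\sin^2(\ell k_i)\;\le\;
C\ell^3\Vert h\Vert^2\;.
$$

Up to a constant factor, $1/\sum_i\sin^2(\ell k_i)$ is the Fourier
transform of the Green function of the lattice $2\ell\bb Z^3$, which
is at most $C/(1+|z|)$ at the point $2\ell z$. Let $L=\lfloor
R/12\rfloor$ and let $h_L$ be the average of $\tau_xh$ over
$x\in\Lambda_L$. By \eqref{mms} and Parseval's identity,
$$
g(R)\;\le\;\Vert h_L\Vert^2\;\le\;\frac{C\ell^3\Vert h\Vert^2}{L^3}
\sum_{|z|\le L/\ell}\frac1{1+|z|}\;\le\;\frac{C\ell}L\,\Vert h\Vert^2\;,
$$
which is the claimed bound.
\end{proof}

\section{Folding}
\label{sec4}

We now prove Proposition \ref{p1}. As in \cite{DP}, we apply
\eqref{lr} to a random set obtained by folding the lattice along a
plane. In place of random currents we expand in paths the half
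difference of the angles at mirror sites. Switching is replaced by the
reversal of a path, an operation used for the XY model in \cite{EL}.

Let $\Lambda$ be a finite box with $\mc R\Lambda=\Lambda$. Put
$V=\Lambda\cap\{x_1<0\}$ and $\bb H=\Lambda\cap\{x_1=0\}$. Let $Q_y=1$
for $y\in\bb H$ and
$$
Q_y\;=\;\frac\beta2\sum_{y'\sim y}\big\{\psi_y\bar\psi_{\mc Ry'}
+\psi_{y'}\bar\psi_{\mc Ry}\big\} \quad\text{for } y\in V\;.
$$
In both cases let $O_y=Q_y\sum_{x\in V,\,x\sim y}\psi_x$.

\begin{lemma}
\label{fold}
There is a random subset $S$ of $V$ such that for all $o\in V$ and
$y\in V\cup\bb H$,
\begin{gather}
\label{f1}
P[o\notin S]\;\le\;6\beta\,g(2|o_1|-1)\;, \\
\label{f2}
\sum_{x\sim y}E\big[G_S(o,x)\,\mb 1\{y\notin S\}\big]\;\le\;
\la(\bar\psi_o-\bar\psi_{\mc Ro})\,O_y\ra_\Lambda\;.
\end{gather}
\end{lemma}

\begin{proof}
For $v\in V\cup\bb H$ write $\psi_v=e^{i\alpha_v}z_v$ and $\psi_{\mc
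Rv}=e^{i\alpha_v}\bar z_v$, where $z=1$ on $\bb H$. If $\alpha$ and
$z|_V$ are uniformly distributed on their tori, so is $\psi$. An edge
$\{u,v\}$ with an endpoint in $V$ and its mirror image together
contribute $K_{uv}{\rm Re}\,(z_u\bar z_v)$ to $-H$, where
$K_{uv}=2\beta\cos(\alpha_u-\alpha_v)$. Moreover, for $x,y\in V$,
$$
Q_y\;=\;\sum_{y'\sim y}\frac{K_{yy'}}2\,z_yz_{y'}\;, \qquad
(\bar\psi_o-\bar\psi_{\mc Ro})\,\psi_x\;=\;
e^{i(\alpha_x-\alpha_o)}(\bar z_o-z_o)\,z_x\;.
$$
Let $\mu(d\alpha)=Z^{-1}\exp\{\beta\sum_{\{u,v\}\subset\bb
H}\cos(\alpha_u-\alpha_v)\}\,d\alpha$, where $Z$ is the partition
function of $\Lambda$. Let $I_{\mb n}$ refer to the graph $V$ with the
couplings $K$.

{\it Expansion.} An excursion is a path of at least two steps which
starts and ends in $\bb H$ and otherwise stays in $V$. For a sequence
$\Omega=(\omega_1,\dots,\omega_k)$ of excursions, $k\ge0$, let
$w(\Omega)=\prod_iw(\omega_i)/k!$, and let $\mb n(\Omega)$ count the
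visits to the sites of $V$. For fixed $\alpha$, the edges between $V$
and $\bb H$ give a factor $\exp\sum_{v\in V,u\in\bb H, u\sim v}
(K_{uv}/2)(z_v+\bar z_v)$. Expand it in a power series and apply
\eqref{wick}. For a monomial $F$ in $z|_V$, $\bar z|_V$ and a bounded
function $a$ we obtain
\begin{equation}
\label{exp}
\la a(\alpha)F\ra_\Lambda\;=\;\sum_{\bs\omega}\sum_\Omega\int a(\alpha)\,
w(\bs\omega)\,w(\Omega)\,I_{\mb n(\bs\omega)+\mb n(\Omega)}[1]\,
\mu(d\alpha)\;.
\end{equation}
Here $\bs\omega$ is a family of paths, and $w(\bs\omega)$ is the
product of their weights. Each path joins a factor $z$ of $F$ to a
factor $\bar z$, or a factor $z$ to $\bb H$, or $\bb H$ to a factor
$\bar z$, and otherwise stays in $V$. Every factor is used once. The
coefficient $1/k!$ arises as follows: $k$ boundary factors of each
type are left over, with coefficient $1/k!^2$, and they can be paired
in $k!$ ways.

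The couplings and the density of $\mu$ have nonnegative Fourier
coefficients in $\alpha$. Hence every term of \eqref{exp} is
nonnegative when $a$ is a character. In particular, the case $a=F=1$
shows that
$$
P[\Omega]\;=\;\int w(\Omega)\,I_{\mb n(\Omega)}[1]\,\mu(d\alpha)
$$
is a probability measure. We set $S=\{v\in V:n_v(\Omega)=0\}$.

{\it Reversal of paths.} Let $y\in V$, and consider the terms of
\eqref{exp} in which both factors $z_y$, $z_{y'}$ of $Q_y$ are joined
to $\bb H$. If $y'\in\bb H$, the second path is trivial. Reverse the
first path, and follow it by the step $(y,y')$ and the second path.
This is a bijection onto excursions with a marked visit to $y$. It
preserves the numbers of visits and, with the factor $K_{yy'}/2$, the
weight. Summing over these two paths therefore amounts to inserting
the factor $N_y=n_y(\Omega)$ in the sum over $\Omega$. For $y\in\bb H$
put $N_y=1$. In both cases $\mb 1\{y\notin S\}\le N_y$. Taking $F=Q_o$
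we get $P[o\notin S]\le E[N_o]=\la Q_o\ra_\Lambda$, and \eqref{f1}
follows from \eqref{gin} and \eqref{mms}.

Next let $x\in V$ and $a=e^{i(\alpha_x-\alpha_o)}$. In the expansion
of $z_oz_xQ_y$ all factors are joined to $\bb H$. Reversing the path
from $o$, we see that these terms cancel the terms of $\bar z_oz_xQ_y$
in which $\bar z_o$ is joined to $\bb H$. Of the remaining terms,
which are nonnegative, we keep those in which $z_x$ is joined to $\bar
z_o$. Summing over this path by \eqref{wick}, we find
\begin{equation}
\label{keep}
\la(\bar\psi_o-\bar\psi_{\mc Ro})\psi_xQ_y\ra_\Lambda\;\ge\;
\sum_\Omega N_y\int e^{i(\alpha_x-\alpha_o)}\,w(\Omega)\,
I_{\mb n(\Omega)}[z_x\bar z_o]\,\mu(d\alpha)\;.
\end{equation}

{\it Comparison with free boundary conditions.} To prove \eqref{f2},
it remains to show that the last integral is at least
$G_S(o,x)P[\Omega]$. Each $v\in V$ is an endpoint of $2n_v(\Omega)$
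steps of $\Omega$. Hence integrating $w(\Omega)\mu(d\alpha)$ over
$\alpha|_{\bb H}$ gives a density $\sum_{m\in\bb Z^V}c_m
e^{2im\cdot\alpha}$, with $c_m=c_{-m}\ge0$.

In $I_{\mb n(\Omega)}$ write $z_v=r_ve^{i\delta_v}$ and fix the moduli
$r$. The angles $\vartheta=\alpha+\delta$ and
$\vartheta'=\alpha-\delta$ then form two independent XY models on $V$
with couplings $\beta r_ur_v$, and $2\alpha=\vartheta+\vartheta'$.
Denote their expectation by $\la\cdot\ra_r$. Up to a common positive
factor depending on $r$, the contributions to $P[\Omega]$ and to the
integral in \eqref{keep} are, respectively,
$$
\sum_mc_m\la\cos m\cdot\vartheta\ra_r^2 \quad\text{and}\quad
r_or_x\sum_mc_m\la\cos(m\cdot\vartheta)\cos(\vartheta_x-\vartheta_o)\ra_r
\,\la\cos m\cdot\vartheta\ra_r\;.
$$
By \eqref{gin}, the second is at least
$r_or_x\la\cos(\vartheta_x-\vartheta_o)\ra_r$ times the first. This
factor is at least $G_S(o,x)$, because $r=1$ on $S$.
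\end{proof}

\noindent{\bf Proof of Proposition \ref{p1}.}
Since $g(1)\ge c$, we may assume that $n$ is large. For $0\in
S\subset\Lambda_n$ we have $|\partial_\beta\varphi_\beta(S)|\le Cn^6$.
By \eqref{lr}, $\varphi_\beta(S)\ge1/2$ if $n^6(\beta_c-\beta)$ is
small enough.

For each of the six planes containing a face of $\Lambda_n$, apply
Lemma \ref{fold} in a large box, with $V$ on the side of the origin.
Let $S_1,\dots,S_6$ be independent samples of the resulting sets, and
let $S\subset\Lambda_{n-1}$ be their intersection. By \eqref{f1} and
Lemma \ref{slide}, $P[0\in S]\ge1/2$. A site of $\partial S$ has a
neighbor $y\in\Lambda_n$ outside some $S_i$, and $G_S\le G_{S_i}$.
Thus
$$
\frac14\;\le\;\sum_{i=1}^6\sum_{y\in\Lambda_n}\sum_{x\sim y}
E\big[G_{S_i}(0,x)\,\mb 1\{y\notin S_i\}\big]\;.
$$
Apply \eqref{f2} and let the boxes increase to $\bb Z^3$. With
$o=-ne_1$, the lattice symmetries give
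\begin{equation}
\label{main}
\frac1{24}\;\le\;\sum_{k=0}^{2n}X_k\;, \qquad
X_k\;=\sum_{y\in o+\Lambda_n,\;y_1=-k}
\la(\bar\psi_o-\bar\psi_{\mc Ro})\,O_y\ra\;.
\end{equation}

For $k\ge1$, $O_y$ is a combination of a bounded number of monomials
$\psi_u\psi_{u'}\bar\psi_{\mc Rv}$, where $u$, $u'$, $v$ are within
distance one of $y$. The distance from $u$ and $u'$ to $\mc Rv$ is at
least $2k-2$. Notice also that $\chi_{n+1}\le Cn\pi_n$ and
$n^2g(n/10)\le C\pi_n$. By \eqref{perm},
\begin{equation}
\label{far}
\sum_{k\ge n/10}X_k\;\le\;C\,g(n/10)\,\chi_{n+1}\;\le\;C\pi_n^2/n
\;\le\;C\pi_n\pi'_n/\sqrt n\;.
\end{equation}

Fix now $k<n/10$. Let $f=O_{-ke_1}-\mc RO_{-ke_1}$,
$$
\Phi\;=\sum_{y\in\Lambda_n,\,y_1=0}\tau_yf\;, \qquad
d(t)\;=\;-\la\bar\Phi\,\tau_{te_1}\Phi\ra\;.
$$
Then $X_k=\la\bar\psi_o\Phi\ra$, and $\Phi$ is odd and supported in
$\{|x_1|\le k+1\}$. The Schwarz inequality for the reflection in
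$\{x_1=-n/2\}$ gives
\begin{equation}
\label{cs}
X_k^2\;\le\;g(n)\,d(n)\;.
\end{equation}

To bound $d(n)$ we compare two directions. Let $\ell=4(k+1)\le n/2$
and $\phi(x)=\prod_i\{1-|x_i|/(2n+1)\}_+$. We have
$$
\sum_{x:x_1=t}\phi(x)\,C_f(x)\;=\;-(2n+1)^{-2}\,\phi(te_1)\,d(t)\;.
$$
By \eqref{sign}, $\sum_{|x_1|\ge\ell}\phi\, C_f\le-c\,d(n)/n$. On the
other hand, $f$ is even under $x_2\mapsto-x_2$ and is supported in
$\{|x_2|\le1\}$. The same identity and \eqref{sign} in the second
direction give $\sum_{|x_2|\ge\ell}\phi\, C_f\ge0$. Subtracting,
$$
c\,d(n)/n\;\le\;\sum_{x\in D}|C_f(x)|\;,
$$
where $D$ is the set of $x\in\Lambda_{2n}$ for which exactly one of
$|x_1|$, $|x_2|$ is at least $\ell$. This set has at most $C\ell R$
points with $|x|=R$, and none with $|x|<\ell$.

For $|x|\ge\ell$ the supports of $f$ and $\tau_xf$ are at distance at
least $|x|/2\ge2k+2$. Bound the monomials of $\bar f\tau_xf$ by
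\eqref{perm}. In each pairing one pair joins the two supports. If
$k\ge1$ there are two more pairs, each of length at least $2k-2$.
Since $g(1)\ge c$, in all cases $|C_f(x)|\le Cg(k)^2g(|x|/2)$.
Therefore
$$
d(n)\;\le\;Cn(k+1)\,g(k)^2\sum_{R\le2n}R\,g(R/2)\;\le\;
Cn(k+1)\,g(k)^2\,\pi_n\;.
$$
By \eqref{cs} and $g(n)\le C\pi_n/n^2$, we get $X_k\le
C\sqrt{k+1}\,g(k)\,\pi_n/\sqrt n$. The sum over $k<n/10$ is at most
$C\pi_n\pi'_n/\sqrt n$. Together with \eqref{main} and \eqref{far},
this proves the proposition. \qed

\section{Resolvent estimates}
\label{sec5}

In this section $\beta<\beta_c$ and $0<\lambda\le1$. Let $\mc G$ be
the real linear span of the functions $\sin\theta_{y,z}$. For
$f,h\in\mc G$ define
$$
\ll h,f\gg\;=\;\sum_x\la h\,\tau_xf\ra\;, \qquad
q^f_x\;=\;\sum_y\partial_{\theta_x}\tau_yf\;, \qquad
\mc B(h,f)\;=\;\sum_x\Gamma(x)\,\la q^h_0\,q^f_x\ra\;,
$$
where $\Gamma$ is the convolution kernel of
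$\gamma+(\lambda-\nu\Delta)^{-1}$ on $\bb Z^3$. For
$f=\sin\theta_{y,y+v}$ we have $q_x^f=\cos\theta_{x,x+v} -
\cos\theta_{x-v,x}$, which has mean zero. So the series converge
exponentially fast, by \eqref{four}. We shall use the standard Green
function bounds
\begin{equation}
\label{green}
0\;\le\;\Gamma(x)\;\le\;\frac{Ce^{-c\sqrt\lambda|x|}}{1+|x|}\;, \qquad
|\Gamma(x+e_i)-\Gamma(x)|\;\le\;
\frac{Ce^{-c\sqrt\lambda|x|}}{(1+|x|)^2}\;\cdot
\end{equation}

The next lemma is the variational bound of \cite{LQSY, LRY}, for test
functions which do not depend on the momenta. Write $j=j^1_0$.

\begin{lemma}
\label{var}
For every $f\in\mc G$,
$$
\ll j,f\gg^2\;\le\;2\,\kappa_\beta(\lambda)\,
\big\{\lambda\ll f,f\gg+\,\mc B(f,f)\big\}\;.
$$
\end{lemma}

\begin{proof}
On the torus let $F=\sum_x\tau_xf$, so that $\mc S_pF=0$ and $\mc
AF=\sum_xp_xq^f_x$. Let $u$ be real and smooth, with bounded
derivatives of all orders $k\ge0$. Then
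$$
\la F\,(\lambda-\mc L)u\ra_N\;=\;
\la u\,(\lambda-\gamma\mc S_\theta)F\ra_N\;+\;\la u\,\mc AF\ra_N\;.
$$
The quadratic forms of $\lambda-\gamma\mc S_\theta$ and of
$\lambda-\nu\mc S_p$ are both dominated by that of $\lambda-\mc L$. By
the Schwarz inequality, $\la F(\lambda-\mc L)u\ra_N^2$ is at most
$$
2\,\la u\,(\lambda-\mc L)u\ra_N\,\Big\{
\la F\,(\lambda-\gamma\mc S_\theta)F\ra_N+
\la\mc AF\,(\lambda-\nu\mc S_p)^{-1}\mc AF\ra_N\Big\}\;.
$$
The noise is additive and the drift has bounded derivatives. Hence the
functions $u$ above are preserved by the semigroup and form a core.
Exchanges of momenta are a bounded perturbation and do not affect the
core property. We may thus take $u=(\lambda-\mc L)^{-1}J$.

Since $\mc S_pp_x=\Delta p_x$, the expression in braces equals
$\lambda\la F^2\ra_N+\sum_{x,y}\Gamma_N(x-y)\la q^f_xq^f_y\ra_N$, where
$\Gamma_N$ is the periodization of $\Gamma$. Divide the inequality by
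$N^6$ and let $N\to\infty$. The static quantities converge by
\eqref{four}, the uniform exponential decay and dominated convergence.
\end{proof}

The overlap with the current is given by a Ward identity, cf.\
\cite{AS}. Integration by parts gives $\la\partial_{\theta_x}f\ra =
\sum_i\la f\,(j^i_x-j^i_{x-e_i})\ra$. Multiplying by $x_1$ and summing
over $x$, we obtain $\ll j,f\gg\,=-\sum_xx_1\la\partial_{\theta_x}f\ra$.
In particular,
\begin{equation}
\label{ward}
\ll j,\sin\theta_{y,y+v}\gg\;=\;v_1\,G(v)\;.
\end{equation}

We now define the test functions. For $n\ge6$, let $\ell=\lfloor
n/6\rfloor$, $U=\{y\in\Lambda_\ell:y_1<0\}$ and
$$
f_n\;=\;\frac1{n\,g(n)\,|U|^2}\sum_{y\in U}\sum_{z\in\mc RU}
\sin\theta_{y,z}\;.
$$
Let $\phi_n$ be the law of $z-y$ for independent uniform points $y\in
U$, $z\in\mc RU$. It is supported in $\{|v|\le n/3\}$ and bounded by
$Cn^{-3}$, and the mean of $v_1$ is $\ell+1$. By \eqref{ward} and
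\eqref{mms},
\begin{equation}
\label{overlap}
\ll j,f_n\gg\;\ge\;1/6\;.
\end{equation}

\begin{lemma}
\label{test}
If $n\le m$ are regular, then $\ll f_n,f_n\gg\;\le Cn$ and
$$
|\mc B(f_n,f_m)|\;\le\;C\,\frac nm\,\log\frac{2m}n\;
\min\big\{1,(\lambda n^2)^{-s/2}\big\}\;.
$$
\end{lemma}

\begin{proof}
Regularity, \eqref{mms} and $g(1)\ge c$ give
\begin{equation}
\label{in}
G(x)\;\le\;C\,g(n)\Big(\frac n{1+|x|}\Big)^{2-s}
\quad\text{for } |x|\le3n\;.
\end{equation}
Thus $\chi_{3n}\le Cn^3g(n)$. By Lemma \ref{slide} and the
monotonicity of $g$,
\begin{equation}
\label{out}
G(x)\;\le\;C\,g(n)\,n/|x| \quad\text{for } |x|\ge n\;.
\end{equation}
It follows that for all $x$,
\begin{equation}
\label{avg}
\bar G_n(x)\;:=\;\frac1{n^3}\sum_{v\in\Lambda_n}G(x+v)\;\le\;
\frac{C\,n\,g(n)}{n+|x|}\;\cdot
\end{equation}

By \eqref{four}, $|\la\sigma f_n\,\tau_x\sigma'f_n\ra|\le
C\{ng(n)\}^{-2}\bar G_n(x)^2$. Hence $M_{f_n}(R)\le C(n+R)^{-2}$ for
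all $R\ge0$. Since $f_n$ is odd, Lemma \ref{odd} at $\mb k=0$ proves
the first claim.

For the second claim, the formula for $q^{f_n}_0$ and translation
invariance give
$$
\mc B(f_n,f_m)\;=\;\frac1{n\,g(n)}\sum_{x,v}\phi_n(v)\,
\{\Gamma(x)-\Gamma(x-v)\}\,\la\cos\theta_{0,v}\;q^{f_m}_x\ra\;.
$$
Recall that $q^{f_m}_x$ has mean zero. By \eqref{four}, and by
\eqref{avg} at scale $m$, for $|v|\le n/3$,
$$
|\la\cos\theta_{0,v}\;q^{f_m}_x\ra|\;\le\;
C\,\frac{G(x)\bar G_m(x-v)+G(x-v)\bar G_m(x)}{m\,g(m)}\;\le\;
C\,\frac{G(x)+G(x-v)}{m+|x|}\;\cdot
$$

For $|x|\le2n$ we bound the difference of the two kernels by their
sum. By \eqref{green}, \eqref{in} and \eqref{avg}, these terms
contribute at most
\begin{align*}
\frac C{nm\,g(n)}\sum_{|x|\le3n}\Gamma(x)\{G(x)+\bar G_n(x)\}
\;&\le\;\frac{Cn^{1-s}}m\sum_{R=1}^{3n}R^{s-1}e^{-c\sqrt\lambda R} \\
&\le\;C\,\frac nm\,\min\big\{1,(\lambda n^2)^{-s/2}\big\}\;.
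\end{align*}
For $|x|>2n$ we use $|\Gamma(x)-\Gamma(x-v)|\le
Cn|x|^{-2}e^{-c\sqrt\lambda n}$ and \eqref{out}. These terms
contribute at most
$$
Cn\,e^{-c\sqrt\lambda n}\sum_{R>2n}\frac1{R(m+R)}\;\le\;
C\,\frac nm\,\log\frac{2m}n\;e^{-c\sqrt\lambda n}\;.
$$
Adding the two bounds concludes the proof.
\end{proof}

\noindent{\bf Proof of Proposition \ref{p2}.}
Part (a) follows from Lemma \ref{var} with $f=f_n$, together with
\eqref{overlap} and Lemma \ref{test}. For part (b) take
$f=\sum_{i=1}^kf_{n_i}$. Then $\ll j,f\gg\;\ge k/6$. Since the $n_i$
grow geometrically, the triangle inequality gives
$$
\lambda\ll f,f\gg\;\le\;C\lambda\Big(\sum_i\sqrt{n_i}\Big)^2
\;\le\;C\lambda n_k\;\le\;C\;.
$$
The form $\mc B$ is symmetric, so Lemma \ref{test} also gives $\mc
B(f,f)\le C\sum_{i,i'}2^{-|i-i'|/2}\le Ck$. By Lemma \ref{var},
$k^2\le Ck\,\kappa_\beta(\lambda)$. \qed

\bigskip

We close with a heuristic comparison with dynamic scaling. By
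\eqref{overlap} and Lemma \ref{test}, the projection of the current on
$f_n$ has squared norm at least $c/n$. If $f_n$ relaxes at rate
$n^{-z}$, it should contribute $n^{z-1}$ to the conductivity. If the
conserved density at scale $n$ relaxes at the same rate, the
conductivity is of order $n^{2-z}$. The two expressions agree for
$z=3/2$.

For $s$ close to one, our proof bounds the rate of relaxation of $f_n$
only by about $n^{-4/3}$. The reason is that Lemma \ref{var} lets the
function $\mc AF$ decay through $\lambda$ and the bare noise alone. At
$\lambda=0$ the same approximation makes each scale add a constant to
the conductivity, whereas each scale is expected to multiply it by a
constant. To capture this effect one would need test functions which
are products over many scales. We have not been able to control their
correlations.

\end{document}
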